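# Locality of the critical temperature for the XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Schramm's locality conjecture for the XY model: the critical temperature is continuous on the set of transient Cayley graphs, for the Benjamini–Schramm topology. The same holds for transient transitive graphs, at every limit whose growth is not cubic. The main tool is an infrared bound that holds on all transient transitive graphs and needs no reflection symmetry. We also prove that the transition is sharp as soon as the volume growth is at least quartic.

## 1 Introduction

Schramm conjectured that the percolation threshold of a transitive graph can be read off from a large ball, provided that one-dimensional graphs are set aside [BNP]. Martineau and Tassion [MT] proved this for abelian Cayley graphs. They asked about other groups and other models, and they emphasized the need for methods that work without reflection symmetry. For percolation, the conjecture was then proved under exponential growth [H], under polynomial growth [CMT], and in general by Easo and Hutchcroft [EH].

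This paper treats the question for a model with a *continuous* symmetry, the XY model. Two things change.

- Order cannot be built in a two-dimensional part of the graph, because of the Mermin–Wagner theorem. The planar block constructions of percolation theory are therefore unavailable. We work at all scales instead, and use the cubic volume growth at each of them.
- There is no Russo formula. We replace it by a lower bound on the temperature derivative of correlations in terms of a Dirichlet energy. This bound comes from reading Ginibre's inequality as a scalar product.

### 1.1 Statement of the locality question

Graphs are infinite, connected, locally finite, simple and transitive, unless they are said to be finite. We write $o$ for a fixed vertex and $|x|$ for the distance from $o$ to $x$. The ball of radius $r$ around $o$ is $B_r$, its cardinality is $V(r)$, and the degree is $\Delta$. A sequence $\mathcal G_n$ *converges* to $\mathcal G$ if, for each $r$, their rooted balls of radius $r$ are eventually isomorphic.

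The XY model on a finite set $\Lambda$ of vertices is the probability measure on $(\mathbb R/2\pi\mathbb Z)^\Lambda$ with density proportional to
$$\exp\Big(\beta\sum_{uv\subset\Lambda}\cos(\theta_u-\theta_v)+h\sum_{v\in\Lambda}\cos\theta_v\Big).$$
Let $m(\beta,h)$ and $G_{\beta,h}(x,y)$ be the limits of $\langle\cos\theta_o\rangle$ and $\langle\cos(\theta_x-\theta_y)\rangle$ as $\Lambda$ exhausts the graph. We omit $h$ when it is zero. Set
$$\chi_r(\beta)=\sum_{x\in B_r}G_\beta(o,x),$$
$$\beta_c=\inf\{\beta: m(\beta,0^+)>0\},\qquad \beta_\chi=\sup\{\beta:\sup_r\chi_r(\beta)<\infty\}.$$

On recurrent graphs, $\beta_c=\infty$ [MW]. Hence $\beta_c$ is discontinuous along $\mathbb Z^2\times\mathbb Z/n\mathbb Z\to\mathbb Z^3$. The analogue of Schramm's conjecture is that recurrence is the only obstruction to continuity.

### 1.2 The infrared bound

On $\mathbb Z^d$ with $d\geq3$, Fröhlich, Simon and Spencer [FSS] proved long-range order through the infrared bound. This bound implies that $\chi_r(\beta)=O(r^2)$ for $\beta<\beta_c$. Its proof uses reflection positivity, which fails already for general Cayley graphs of $\mathbb Z^3$.

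Other proofs of order [KK, GS] avoid reflections, but they require a very low temperature and so do not locate $\beta_c$. Near-critical bounds for XY models on $\mathbb Z^d$ above four dimensions are obtained in [DMPS]. We know of no published locality theorem for the XY model.

### 1.3 Main results

**Theorem 1.1.** *Let $\mathcal G_n$ be transient graphs converging to $\mathcal G$. If the $\mathcal G_n$ are Cayley graphs, or if $\mathcal G$ does not have cubic growth, then*
$$\beta_c(\mathcal G_n)\xrightarrow[n\to\infty]{}\beta_c(\mathcal G).$$
*In all cases, $\limsup\beta_c(\mathcal G_n)\le\beta_c(\mathcal G)$.*

The proof rests on the following finite-size criterion.

**Theorem 1.2.** *There is a constant $C$, depending only on $\Delta$, such that on every transient graph of degree $\Delta$, for all $\beta\ge0$ and all integers $r\geq1$,*
$$\beta_c\le\beta+\frac{Cr^2}{\chi_r(\beta)}.$$

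In other words, $\chi_r(\beta)\le Cr^2/(\beta_c-\beta)$ for all $\beta<\beta_c$. Taking $\beta=0$ shows that $\beta_c\le C$. So the transient graphs are exactly those with $\beta_c<\infty$.

The lower bound in Theorem 1.1 requires sharpness of the transition.

**Theorem 1.3.** *If $V(r)\ge cr^4$ for some $c>0$ and all $r$, then $\beta_c=\beta_\chi$.*

Here are three applications.

**Example 1.** For $d\geq4$ and any generating set, the critical point of $\mathbb Z^3\times(\mathbb Z/n\mathbb Z)^{d-3}$ converges to that of $\mathbb Z^d$.

**Example 2.** The transition is sharp on every Cayley graph of $\mathbb Z^4$ and of the Heisenberg group.

**Example 3.** Consider transient graphs of degree $\Delta\geq3$ whose girth tends to infinity. Then $\beta_c$ converges to the solution of $(\Delta-1)I_1(\beta)=I_0(\beta)$, where $I_0$ and $I_1$ are modified Bessel functions. This is the value of $\beta_\chi$ on the regular tree.

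### 1.4 Questions

Our method does not prove sharpness in dimension three.

**Question 1.** Does $\beta_c=\beta_\chi$ hold on graphs of cubic growth, for instance on $\mathbb Z^3$?

A positive answer would remove the exception in Theorem 1.1.

**Question 2.** Is $\beta_\chi$ local among all graphs of superlinear growth, including the recurrent ones?

**Question 3.** Does Theorem 1.1 hold for the $O(N)$ model with $N\ge3$?

### 1.5 Organization of the paper

Section 2 sets up the correlation inequalities and the geometry. It then reduces Theorems 1.1 and 1.3 to two statements, Theorem 1.2 and Lemma 2.7. These are proved in Sections 3 and 4 respectively. The central estimate is Lemma 2.5.

## 2 Correlations, volume growth and locality

### 2.1 Ginibre's inequality as a scalar product

Let $\Lambda$ be a finite set with couplings $J_{uv}\ge0$. A field $h$ is encoded by a ghost vertex $\mathfrak g$, coupled to every vertex with strength $h$. For $q\in\mathbb Z^\Lambda$, set
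$$G(q)=\langle e^{iq\cdot\theta}\rangle=\langle\cos q\cdot\theta\rangle .$$
A vertex also denotes the corresponding unit vector of $\mathbb Z^\Lambda$. Thus $G(x,y)=G(x-y)$, and the magnetization at $x$ is $G(x,\mathfrak g)$. We write
$$I(a,b)=\operatorname{Cov}(\cos a\cdot\theta,\cos b\cdot\theta)=\tfrac12\big(G(a+b)+G(a-b)\big)-G(a)G(b).$$
Note that $\partial G(a)/\partial J_{uv}=I(a,u-v)$.

The next lemma is Ginibre's duplication argument [Gi]. We will apply the Cauchy–Schwarz inequality to it, as is done for lattice Gaussians in [RS].

**Lemma 2.1.** *Let $J\ge J'\geq0$. There are vectors $[p]$, $p\in\mathbb Z^\Lambda$, in a Hilbert space such that, whenever $p\equiv p'\pmod 2$,*
$$[p]\cdot[p']=G_J\Big(\frac{p+p'}2\Big)\,G_{J'}\Big(\frac{p-p'}2\Big).$$

*Proof.* Take two independent copies and substitute $\theta=\alpha-\gamma$, $\theta'=\alpha+\gamma$. This map preserves the Haar measure. Up to normalization, the right-hand side becomes
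$$\iint e^{ip\cdot\alpha}e^{-ip'\cdot\gamma}\exp\sum_e\Big((J_e+J'_e)\cos\nabla_e\alpha\cos\nabla_e\gamma+(J_e-J_e')\sin\nabla_e\alpha\sin\nabla_e\gamma\Big)\,d\alpha\,d\gamma .$$
The exponential expands as a nonnegative combination of products $F(\alpha)F(\gamma)$ with $F$ real. The kernel is therefore positive semidefinite. ∎

In particular $G(p)=\|[p]\|^2\ge0$, and
$$\|[p]-[-p]\|^2=2G_J(p)-2G_{J'}(p).\tag{1}$$
From now on $J'=J$, unless stated otherwise. Then
$$\|[a+b]-[a-b]\|^2=2I(a,b).\tag{2}$$

By (1), correlations increase with the couplings. Their infinite-volume limits therefore exist and are invariant under automorphisms, and the inequalities below pass to the limit. By Fatou's lemma, in infinite volume,
$$\frac{d}{d\beta}G(a)\ge\sum_{uv}I(a,u-v),$$
the sum being over the edges of the graph. We only differentiate nondecreasing functions of $\beta$. Lower bounds on their derivatives hold almost everywhere and may be integrated.

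### 2.2 Random walk inequalities

The inequalities of Lemmas 2.2 and 2.4 are classical [BFS, Si, Li, Ri, A, F]. We derive the forms we need from the representation of [BFS]. Let $G_S$ denote correlations when only the couplings inside $S$ are kept.

**Lemma 2.2.**

(a) *For any vertices $x,x_1,\dots,x_k,y_0,\dots,y_k$,*
$$G\Big(x+\sum_ix_i-\sum_jy_j\Big)\le\sum_jG(x,y_j)\,G\Big(\sum_ix_i-\sum_{l\ne j}y_l\Big).$$

(b) *If $x\in S$ and $y\notin S$, then $G(x,y)\le\frac12\sum_{u\in S,\,v\notin S}G_S(x,u)J_{uv}G(v,y)$.*

*Proof.* For $\ell\in[0,1]^\Lambda$, put $\sigma_v=\sqrt{1-\ell_v}\,e^{i\theta_v}$ and
$$Z_\ell(F)=\int F(\sigma)\exp\Big(\frac12\sum_{u,v}J_{uv}\sigma_u\bar\sigma_v\Big)d\theta,\qquad Z_\ell=Z_\ell(1).$$
These are set to zero if some $\ell_v>1$. Write $\partial_x=\partial/\partial\sigma_x$. Expanding in monomials, one checks that
$$Z_\ell(\bar\sigma_xF)=\int_0^\infty Z_{\ell+s\delta_x}\Big(\partial_xF+\frac12\sum_yJ_{xy}\bar\sigma_yF\Big)ds .$$
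For a walk $\omega=(\omega_0,\dots,\omega_n)$, let $J_\omega=\prod_i(J_{\omega_{i-1}\omega_i}/2)$. Let $\nu_\omega$ be the image of Lebesgue measure on $\mathbb R_+^{n+1}$ under $(s_i)\mapsto\sum s_i\delta_{\omega_i}$. Iterating the identity gives
$$Z_\ell(\bar\sigma_xF)=\sum_{\omega:\,\omega_0=x}J_\omega\int Z_{\ell+\ell'}(\partial_{\omega_n}F)\,\nu_\omega(d\ell').\tag{3}$$
The remainder vanishes because $\nu_\omega([0,1]^\Lambda)=\prod_v1/k_v!$, where $k_v$ counts the visits to $v$. In particular,
$$G(x,y)=\sum_{\omega:x\to y}z(\omega),\qquad z(\omega)=J_\omega\int\frac{Z_\ell}{Z_0}\,\nu_\omega(d\ell).$$

Increasing $\ell$ lowers the couplings. So (1) and (2) give three facts:

1. $Z_\ell(M)\le Z_\ell\,\langle M\rangle$ for every monomial $M$;
2. $Z_\ell/Z_0$ decreases when the couplings increase;
3. $Z_{\ell+\ell'}Z_0\ge Z_\ell Z_{\ell'}$ if $\ell$ and $\ell'$ have disjoint supports. Indeed, the mixed derivatives of $\log Z_\ell$ in two distinct radii $|\sigma_u|,|\sigma_v|$ are nonnegative.

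Part (a) follows from (3) and fact 1. These also give the following splitting bound. The walks to $y$ that begin with $\omega$ and then step to $v$ have total weight at most
$$\tfrac12z(\omega)J_{\omega_nv}G(v,y).\tag{4}$$
For (b), apply (4) at the first exit from $S$, and then use fact 2. ∎

**Lemma 2.3.** *For every finite set $U$,*
$$\Big(\sum_{y\in U}G(z,y)G(y,x)\Big)^2\le2G(z,x)\sum_{y,y'\in U}G(z,y)G(y,y')G(y',x).$$
*In particular, $G(z,x)\ge\frac12G(z,y)G(y,x)$.*

*Proof.* Apply Cauchy–Schwarz to $[z-x]$ and $\sum_{y\in U}[z+x-2y]$. The squared norm of the second vector is $\sum_{y,y'}G(z+x-y-y')G(y,y')$. Bound it by Lemma 2.2(a). ∎

For $\beta$ in a compact subset of $(0,\infty)$, it follows that
$$G(v',x)\le CG(v,x)\quad\text{whenever }v\sim v'.\tag{5}$$

**Lemma 2.4.** *For $h=0$ and $\beta$ in a compact subset of $(0,\infty)$,*
$$G(x+y-z-w)\ge G(x,z)G(y,w)+G(x,w)G(y,z)-C\sum_vG(x,v)G(y,v)G(z,v)G(w,v).$$

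*Proof.* Applying (3) twice expresses the left-hand side as a sum over the two pairings and over pairs of walks $\omega,\omega'$. Discard the pairs that intersect. By fact 3, each remaining pair has weight at least $z(\omega)z(\omega')$. By (4) and (5), the walks from $x$ to $z$ that visit $v$ have total weight at most $CG(x,v)G(v,z)$. A union bound over the intersection point $v$ concludes. ∎

As in [DT], for a finite set $S\ni o$, we put
$$\varphi_\beta(S)=\frac\beta2\sum_{u\in S,\ v\notin S,\ v\sim u}G_S(o,u).$$
If $\varphi=\varphi_\beta(S)<1$, Lemma 2.2(b) gives $\chi_r\le|S|/(1-\varphi)$ and $m\le\varphi m+h|S|/2$. Conversely, if $\chi_r$ is bounded, then $\varphi_\beta(B_r)\to0$. Hence
$$0<\beta_\chi=\sup\{\beta:\varphi_\beta(S)<1\text{ for some }S\}\le\beta_c.\tag{6}$$
For $\beta>\beta_\chi$, the inequalities $\varphi_\beta(B_k)\ge1$ give
$$\chi_r(\beta)\ge cr.\tag{7}$$

### 2.3 A lower bound on the derivative

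**Lemma 2.5.** *For any vertices $o,x,u,v$,*
$$I(o-x,u-v)\ge\frac12\Big(\sqrt{G(o,u)G(v,x)}-\sqrt{G(o,v)G(u,x)}\Big)^2.$$

*Proof.* Let $a=o-x$, $b=u-v$ and $p=o+x-u-v$. Let $P=G(o,u)G(v,x)$ and $P'=G(o,v)G(u,x)$. Then
$$[a-b]\cdot[p]=P,\qquad[a+b]\cdot[p]=P',\qquad\|[p]\|^2=G(p)\le P+P',$$
the last inequality being Lemma 2.2(a). By (2) and Cauchy–Schwarz,
$$(P-P')^2\le2I(a,b)(P+P')\le2I(a,b)\big(\sqrt P+\sqrt{P'}\big)^2.\qquad∎$$

Let $\mathcal E(f)=\sum_{uv}(f(u)-f(v))^2$, and let $\mathcal E_R(f)$ be the same sum over the edges inside $B_R$. Taking $x=\mathfrak g$ in Lemma 2.5 gives
$$\frac{d}{d\beta}m\ge\frac m2\,\mathcal E\Big(\sqrt{G_{\beta,h}(o,\cdot)}\Big).\tag{8}$$

Now let $h=0$ and fix a weight $w\ge0$. Throughout the paper we write
$$g(y)=\sqrt{G(o,y)},\qquad\psi(y)^2=\sum_xw(x)G(y,x).$$
If $\psi$ is finite, Lemma 2.5 and the triangle inequality in $\ell^2(w)$ give
$$\frac d{d\beta}\sum_xw(x)G(o,x)\ge\frac12\sum_{uv}\big(g(u)\psi(v)-g(v)\psi(u)\big)^2.\tag{9}$$

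### 2.4 Volume growth

By theorems of Gromov and Trofimov, either $V(r)\asymp r^D$ for an integer $D$, or the growth is superpolynomial. By Varopoulos's theorem, the graph is recurrent exactly when $D\le2$. See [W] for both.

We also use the following result of Tessera and Tointon [TT, Theorem 1.12]. *For each integer $k\geq1$ there is $\varepsilon_k>0$ such that, if a transitive graph satisfies $V(n)\le\varepsilon_kn^{k+1}V(1)$ for some $n\ge1$, then $V(r)=O(r^{k(k-1)/2+1})$.*

Apply it with $k=2$ and $k=4$ to the graph in which vertices at distance at most $r$ are adjacent. We obtain a universal $\varepsilon>0$ such that, for all integers $n,r\ge1$,
$$\frac{V(nr)}{V(r)}\ge\begin{cases}\varepsilon n^3&\text{if the graph is transient,}\\ \varepsilon n^5&\text{if its growth is superpolynomial.}\end{cases}\tag{10}$$
In particular, a limit of transient graphs is transient.

Let $\bar f_\rho(y)$ be the average of $f$ on the ball of radius $\rho$ around $y$. The first two inequalities below go back to [CS] and [SW]. We refer to [LP, Chapter 8] for unimodularity and mass transport.

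**Lemma 2.6.** *On a unimodular graph, for every integer $\rho\geq1$,*
$$\sum_{y\in B_r}\big(f(y)-\bar f_\rho(y)\big)^2\le2\rho^2\mathcal E_{r+\rho}(f).\tag{11}$$
*On a nonunimodular graph, for integers $\rho\ge r\geq1$,*
$$\sum_{B_r}f^2\le C\mathcal E_{2\rho}(f)+C\rho^{-2}\sum_{B_{2\rho}}f^2.\tag{12}$$
*On a transient graph, put $d=3$ if the growth is polynomial and $d=4$ otherwise. Then, for all integers $r\ge K\ge1$,*
$$\sum_{B_r}f^2\le C_0K^2r^2\,\mathcal E_{2Kr}(f)+C_0K^{-d}\sum_{B_{2Kr}}f^2.\tag{13}$$
*The constants $C$ and $C_0$ depend only on $\Delta$.*

*Proof.* Join each $y$ to a uniform point of its $\rho$-ball by a uniform geodesic. By mass transport, the expected number of these paths through a given vertex is at most $\rho+1$. Cauchy–Schwarz along the paths gives (11).

Suppose that $\Gamma=\operatorname{Aut}(\mathcal G)$ is not unimodular. The ratio $\lambda(x,y)=|\Gamma_yx|/|\Gamma_xy|$ is a nontrivial multiplicative cocycle, and $\sum_{y\sim x}\lambda(x,y)=\Delta$. So $\sqrt{\lambda(o,\cdot)}$ is a positive eigenfunction of the adjacency operator, with eigenvalue
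$$\Delta-\tfrac12\sum_{y\sim o}\big(1-\sqrt{\lambda(o,y)}\big)^2.$$
For some neighbour $y$, $\lambda(o,y)$ is a ratio of distinct integers at most $\Delta$. Schur's test then gives $\mathcal E(F)\ge c(\Delta)\sum F^2$ for all finitely supported $F$. Apply this to the product of $f$ with a $\rho^{-1}$-Lipschitz cutoff that equals $1$ on $B_\rho$ and vanishes at distance $2\rho$. This proves (12).

For (13), take $\rho=Kr$. In the nonunimodular case, use (12) and $\rho^{-2}\le K^{-4}$. In the unimodular case, use (10), (11) and
$$\sum_{B_r}\bar f_\rho^{\,2}\le\frac{V(r)}{V(\rho)}\sum_{B_{r+\rho}}f^2.\qquad∎$$

### 2.5 Proofs of Theorems 1.1 and 1.3

Theorem 1.2 says that a large value of $\chi_r/r^2$ forces order. The converse is the following lemma, proved in Section 4.

**Lemma 2.7.** *On a transient graph, $\sup_r\chi_r(\beta)/r^2=\infty$ for every $\beta>\beta_c$. If $V(r)\ge cr^4$, the same holds for every $\beta>\beta_\chi$.*

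*Proof of Theorem 1.3.* If $\beta>\beta_\chi$, then Lemma 2.7 and Theorem 1.2 give $\beta_c\le\beta$. The inequality $\beta_\chi\le\beta_c$ is (6). ∎

*Proof of Theorem 1.1.* The limit $\mathcal G$ is transient, and the $\mathcal G_n$ eventually have the same degree as $\mathcal G$. Let $\beta>\beta_c(\mathcal G)$ and $\delta>0$. By Lemma 2.7, there is $r$ with $Cr^2/\chi_r(\beta)<\delta$. This remains true when $\chi_r$ is computed in a large enough finite ball of $\mathcal G$. By monotonicity, it then holds in $\mathcal G_n$ for large $n$. Theorem 1.2 gives $\beta_c(\mathcal G_n)\le\beta+\delta$, which proves the upper bound.

The quantity $\varphi_\beta(S)$ depends only on a finite ball. So (6) gives
$$\liminf\beta_c(\mathcal G_n)\ge\liminf\beta_\chi(\mathcal G_n)\ge\beta_\chi(\mathcal G).$$
By Theorem 1.3, this concludes the proof unless $\mathcal G$ has cubic growth.

Finally, suppose that $\mathcal G$ has cubic growth and that the $\mathcal G_n$ are Cayley graphs. We use compactness of marked groups, as in [MT]. Any subsequence has a further subsequence along which the marked groups $\Gamma_n$ converge to a marked group $\Gamma$ with Cayley graph $\mathcal G$.

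The group $\Gamma$ is virtually nilpotent, hence finitely presented. So eventually $\Gamma_n=\Gamma/N_n$, and $N_n$ meets any given ball trivially for large $n$. If $N_n$ were infinite, it would contain an element of infinite order. Then $\Gamma_n$ would have at most quadratic growth, contrary to transience. Thus $N_n$ lies in the largest finite normal subgroup of $\Gamma$, and so it is eventually trivial. Hence $\mathcal G_n=\mathcal G$ for all large $n$. ∎

## 3 Proof of Theorem 1.2

In this section the graph is transient, and constants depend only on $\Delta$. Let $d$ and $C_0$ be as in (13). Put $p=d-\frac12$, and fix an integer $K$ such that
$$C_0K^{-d}(2K)^p\le\tfrac14,\qquad 8C_0K^{2-d}\le1.$$

### 3.1 Sketch of proof

We raise $\beta$ a little at each scale, with summable increments, as in the multiscale arguments for percolation [CMT, EH].

**Step 1.** Suppose that $\chi$ fails to grow like $r^p$ over a bounded range of scales. Since the volume grows faster, the two-point function must decay there. By (9), the derivative of $\log\chi$ is then of order at least $\chi_r/r^2$. A small increase of $\beta$ restores the growth.

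**Step 2.** Once $\chi_r/r^2$ is large at all scales, (8) makes the magnetization grow so fast that it becomes macroscopic, however small the field.

### 3.2 Passing to the next scale

**Lemma 3.1.** *There are constants $L$ and $C_1$ with the following property. For every $\beta\geq0$ and every integer $r\ge K$, some integer $r'\in[2r,Lr]$ satisfies*
$$\chi_{r'}\Big(\beta+\frac{C_1r^2}{\chi_r(\beta)}\Big)\ge\Big(\frac{r'}r\Big)^p\chi_r(\beta).$$

*Proof.* Choose $n$ so that $L=1+4Kn$ satisfies $2^n>L^p$. Let $M=\chi_r(\beta)$. Suppose that $\delta>0$ satisfies
$$\chi_{2Kr}(\beta+\delta)\le(2K)^pM\qquad\text{and}\qquad\chi_{Lr}(\beta+\delta)\le L^pM .$$
It suffices to show that $\delta\le Cr^2/M$.

Let $R_i=r+(4i-2)Kr$ for $1\le i\le n$, and fix $t\in[\beta,\beta+\delta]$. Since $2^n>L^p$, there is an $i$ such that, at inverse temperature $t$,
$$\chi_{R_i+2Kr}\le2s,\qquad\text{where }s=\chi_{R_i-2Kr}\ge M.$$
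Let $w$ be the indicator of $B_{R_i}$. By transitivity, $s\le\psi^2\le2s$ on $B_{2Kr}$. So $f=g/\psi$ satisfies
$$\sum_{B_r}f^2\ge\frac M{2s},\qquad\sum_{B_{2Kr}}f^2\le\frac{(2K)^pM}s .$$
By (13) and the choice of $K$, we get $C_0K^2r^2\mathcal E_{2Kr}(f)\ge M/(4s)$. Then (9) gives
$$\frac d{dt}\chi_{R_i}\ge\frac{s^2}2\,\mathcal E_{2Kr}(f)\ge\frac{M^2}{8C_0K^2r^2}.$$
Thus $\sum_i\chi_{R_i}$ increases at least at this rate on $[\beta,\beta+\delta]$, while staying below $nL^pM$. Hence $\delta\le8nL^pC_0K^2r^2/M$. ∎

### 3.3 From large sums to magnetization

**Lemma 3.2.** *Let $h>0$, and let $r\ge K$ be an integer. Wherever $m^2\le1/(16V(r))$,*
$$\frac d{d\beta}\log m\ge c\,\frac{\chi_r(\beta)}{r^2}.$$

*Proof.* In finite volume, write
$$\langle\cos(\theta_o-\theta_y)\rangle=\langle\cos(\theta_o+\theta_y)\rangle+2\langle\sin\theta_o\sin\theta_y\rangle.$$
The first term is $G(o+y-2\mathfrak g)$, which is at most $2m^2$ by Lemma 2.2(a). The second term is nonnegative: given all the cosines, the signs of the sines form a ferromagnetic Ising model. Integration by parts along the global rotation gives
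$$h\sum_y\langle\sin\theta_o\sin\theta_y\rangle=\langle\cos\theta_o\rangle\le1.$$
So, in infinite volume, $G_{\beta,h}(o,\cdot)$ is at most $2m^2$ plus a summable function. Since $m>0$, the function
$$f=\Big(\sqrt{G_{\beta,h}(o,\cdot)}-2m\Big)_+$$
has finite support.

Iterate (13) along the radii $(2K)^jr$. Since $8C_0K^{2-d}\le1$, this gives
$$\sum_{B_r}f^2\le2C_0K^2r^2\,\mathcal E(f).$$
On the other hand, $G_{\beta,h}\ge G_\beta$ and $\chi_r\ge1$, so
$$\sum_{B_r}f^2\ge\tfrac12\chi_r-4m^2V(r)\ge\tfrac14\chi_r.$$
We conclude by (8), because truncation does not increase the energy. ∎

*Proof of Theorem 1.2.* Since $\chi_r\le\chi_K$ for $r\le K$, we may assume that $r\ge K$. Starting from $(r_0,\beta_0)=(r,\beta)$, iterate Lemma 3.1. We get sequences $r_j$ and $\beta_j$ such that $X_j=\chi_{r_j}(\beta_j)/r_j^2$ satisfies
$$X_j\ge(r_j/r)^{d-5/2}X_0\ge2^{j/2}X_0,\qquad\beta_{j+1}=\beta_j+C_1/X_j.$$
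Hence $\beta_\infty=\lim\beta_j\le\beta+4C_1/X_0$.

Let $\mu_j=\frac14V(r_j)^{-1/2}$ and fix $h>0$. By Lemma 3.2, the set of $t\ge\beta_\infty$ for which $\mu_{j+1}<m(t,h)\le\mu_j$ is an interval of length at most
$$C\,\frac{\log V(r_{j+1})}{X_j}.$$
These bounds are summable. If $d=3$, they are $O(r_j^{-1/2}\log r_j)$. If $d=4$, they are $O(r_j^{-1/2})$, because $\log V(r)=O(r)$.

Given $\delta>0$, choose $k$ so that their sum over $j\ge k$ is less than $\delta$. Since $m(\beta_\infty,h)>0$ and $\mu_j\to0$, we get $m(\beta_\infty+\delta,h)>\mu_k$. As $k$ does not depend on $h$, this proves $\beta_c\le\beta_\infty$. ∎

## 4 Proof of Lemma 2.7

Since $\beta_\chi\le\beta_c$, it suffices to prove the first assertion under cubic growth, and then the second assertion.

### 4.1 Cubic growth

We follow the uniqueness argument of [MMP]. Let
$$U(t,h)=\frac12\sum_{v\sim o}G_{t,h}(o,v).$$
The graph is amenable. Along a Følner sequence, the logarithm of the partition function per vertex converges to $\log I_0(h)+\int_0^\beta U(t,h)\,dt$. The field changes this quantity by at most $h$. Therefore
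$$0\le\int_0^\beta\big(U(t,h)-U(t,0)\big)\,dt\le h.$$
So, for almost every $t$, the correlations $G^+=\lim_{h\downarrow0}G_{t,h}$ and $G=G_t$ agree on every edge. Given $\beta>\beta_c$, pick such a $t$ in $(\beta_c,\beta)$.

Apply Lemma 2.1 to the pair $(G^+,G)$. By (1), $[u-v]=[v-u]$ for every edge $uv$. Taking the scalar product with $[u+v-2o]$ gives
$$G^+(o,u)G(o,v)=G^+(o,v)G(o,u).$$
So $G^+(o,\cdot)/G(o,\cdot)$ is constant, and its value at $o$ is $1$. Lemma 2.3 with $y=\mathfrak g$ gives $G^+(o,x)\ge\frac12m(t,0^+)^2>0$. Hence $\chi_r(\beta)\ge cV(r)\geq c'r^3$.

### 4.2 Hypotheses and notation

From now on, $V(r)\ge cr^4$. We assume, for a contradiction, that some $\beta_3>\beta_\chi$ satisfies
$$\chi_r(\beta_3)\le Ar^2\qquad\text{for all }r\ge1.\tag{14}$$
Fix $\beta_\chi<\beta_0<\beta_1<\beta_2<\beta_3$. Constants may depend on these data and on the graph. The inverse temperature is denoted by $t\in[\beta_0,\beta_3]$, and radii need not be integers.

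We first show that the two-point function has a small $\ell^2$ norm over long ranges of scales. We then deduce a mean-field differential inequality, which makes $\chi_r$ blow up.

Define
$$E_s(t)=\inf\big\{\mathcal E_s(f):\ g/2\le f\le2g\text{ on }B_s\big\}.$$
This quantity is nondecreasing in $s$.

**Lemma 4.1.** *For $t<t'$ and $s\geq1$,*
$$\frac{\chi_s(t)}{s^2}\le C\exp\Big(-c\int_t^{t'}E_s\Big).$$
*In particular, $\int_{\beta_0}^{\beta_3}E_s\le C\log(2s)$.*

*Proof.* Take $w(x)=e^{-|x|/s}$ and $Y=\sum_xw(x)G(o,x)$. By (14), we have $\chi_s/e\le Y\le Cs^2$. By transitivity, $Y/e\le\psi^2\le eY$ on $B_s$. So $f=\sqrt Y\,g/\psi$ is admissible in the definition of $E_s$, and (9) gives $Y'\ge YE_s/(2e^2)$. Now integrate. ∎

Suppose that the graph is not unimodular. Then (7), (12) and (14) give $cs\le\chi_s\le CE_{2s}+C$, which contradicts Lemma 4.1. *We may therefore assume that the graph is unimodular.*

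**Lemma 4.2.** *For every vertex $z$ and every ball $U$ of radius $s$,*
$$\sum_{y\in U}G(z,y)\le2\chi_{2s}.$$

*Proof.* Call this sum $H$, and let $k$ be the largest distance from $z$ to a point of $U$. Take square roots in Lemma 2.3 and sum over all $x$ within distance $n$ of $z$. By Cauchy–Schwarz,
$$(H\chi_{n-k})^2\le\chi_n\cdot2H\chi_{2s}\chi_{n+k}.$$
By (14), $\liminf_n\chi_{n+k}/\chi_{n-k}=1$. ∎

### 4.3 Bounds on the bubble diagram

For $0<\tau\le1$, let $\rho(\tau)$ be the least integer $\rho\ge1$ such that $\chi_{2\rho}(t)\le\tau^2V(\rho)/32$. By (14), $\rho(\tau)\le C/\tau$. The next lemma uses Ledoux's truncation argument for improved Sobolev inequalities [Le].

**Lemma 4.3.** *For $b$ large and $0<\tau_0\le1$,*
$$\sum_{z\in B_b:\ g(z)\le\tau_0}G(o,z)^2\le CE_{b^2}(t)\sup_{\tau\le\tau_0}\big(\tau\rho(\tau)\big)^2+\frac Cb.$$

*Proof.* Let $f$ be admissible for $E_{b^2}$. For $\tau$ a power of $2$, set
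$$U_\tau=\{z\in B_b:2\tau<f(z)\le4\tau\},\qquad f_\tau=\min\big((f-\tau)_+,\tau\big).$$
The vertices in the sum lie in sets $U_\tau$ with $\tau\le\tau_0$, and $G(o,\cdot)\le64\tau^2$ on $U_\tau$. The levels $\tau<b^{-3/2}$ contribute at most $64b^{-3}\chi_b\le C/b$.

For any other level, $\rho=\rho(\tau)$ satisfies $b+\rho\le b^2$. By Lemma 4.2, the average of $f_\tau$ on any ball of radius $\rho$ centred in $B_b$ is at most
$$2\big(2\chi_{2\rho}/V(\rho)\big)^{1/2}\le\tau/2.$$
Since $f_\tau=\tau$ on $U_\tau$, inequality (11) gives $|U_\tau|\tau^2\le8\rho^2\mathcal E_{b^2}(f_\tau)$. So $U_\tau$ contributes at most $C(\tau\rho)^2\mathcal E_{b^2}(f_\tau)$. Finally, $\sum_\tau\mathcal E_{b^2}(f_\tau)\le\mathcal E_{b^2}(f)$. ∎

Let $D_b(t)=\sum_{z\in B_b}G(o,z)^2$. Taking $\tau_0=1$ gives, for large $b$,
$$D_b(t)\le CE_{b^2}(t)+C.\tag{15}$$
Average this over $t\in[\beta_2,\beta_3]$. By Lemma 4.1 and monotonicity, $D_b(\beta_2)\le C\log b$ for $b\geq2$.

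Next, apply Lemma 2.2(b) with $S=B_k$ for each $k<|z|$, and add the resulting inequalities. By Cauchy–Schwarz, $|z|\,G(o,z)\le CD_{2|z|}$. Thus, for $t\le\beta_2$ and $|z|\ge2$,
$$G(o,z)\le C\,\frac{\log|z|}{|z|}.\tag{16}$$
In particular, for large $a$, we have $g(z)\le a^{-1/3}$ whenever $|z|>a$.

By Section 2.4, one of the two cases of the next lemma applies.

**Lemma 4.4.**

(i) *If $V(r)\ge cr^5$, then $\sum_zG_{\beta_1}(o,z)^2<\infty$.*

(ii) *If $V(r)\asymp r^4$, then for all $\eta>0$ and $L>1$ there are arbitrarily large $a$ such that*
$$\sum_{a<|z|\le a^L}G_{\beta_1}(o,z)^2\le\eta.$$

*Proof.* (i) Here $\rho(\tau)\le C\tau^{-2/3}$. Apply Lemma 4.3 with $b=2a$ and $\tau_0=a^{-1/3}$, and average over $t\in[\beta_1,\beta_2]$. The shell $a<|z|\le2a$ contributes at most $Ca^{-2/9}\log a$. This is summable over dyadic $a$.

(ii) Suppose that the sum exceeds $\eta$ for all large $a$. Set
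$$\xi(s,t)=\sup_{\rho\ge s}\frac{\chi_\rho(t)}{\rho^2}.$$
Let $\tau\le a^{-1/3}$ and $\rho=\rho(\tau)$. Since $V(\rho)\ge32/\tau^2$, we have $\rho\ge a^{1/7}$ for large $a$. By minimality of $\rho$,
$$(\tau\rho)^2\le\frac{32\rho^2\chi_{2\rho}}{V(\rho-1)}\le C\xi(a^{1/7},t).$$
Lemma 4.3 therefore gives $E_{a^{2L}}(t)\ge c/\xi(a^{1/7},t)$ for $t\in[\beta_1,\beta_2]$. Put $N=14L$. By Lemma 4.1, for large $s$ and $\beta_1\le t-\delta<t\le\beta_2$,
$$\xi(s^N,t-\delta)\le C\exp\big(-c\delta/\xi(s,t)\big).\tag{17}$$

Our assumption also gives $D_b(\beta_1)\to\infty$. By (15), $E_s\to\infty$ uniformly on $[\beta_1,\beta_2]$. So, by Lemma 4.1, $\xi(s,t_0)\to0$ for $t_0=(\beta_1+\beta_2)/2$.

Choose $\xi_0>0$ small, and then $s_0$ large with $\xi(s_0,t_0)\le\xi_0$. Define
$$s_{j+1}=s_j^N,\qquad\xi_{j+1}=\xi_j^{2N},\qquad t_{j+1}=t_j-\sqrt{\xi_j}.$$
If $\xi_0$ is small enough, all the $t_j$ exceed $\beta_1$, and (17) gives $\xi(s_j,t_j)\le\xi_j$ by induction. But $\xi(s_j,t_j)\ge s_j^{-2}$. Hence $\xi_0^{(2N)^j}\ge s_0^{-2N^j}$ for all $j$, which is false. ∎

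### 4.4 A mean-field inequality

We choose two scales $R\le r$.

- In case (i), $R$ is a large fixed integer and $r\to\infty$.
- In case (ii), we apply Lemma 4.4 with $L=3600$ and a small fixed $\eta$. We let $a\to\infty$ along the values it provides, and set $R=\lfloor a^4\rfloor$ and $r=a^{120}$.

In both cases, $V(R)^6\le Cr^{4/5}$.

Fix $t\in[\beta_0,\beta_1]$. Let $i\ge0$ maximize $8^{-i}\chi_{2^ir}(t)$. Write $M$ for the maximum and $s=2^ir$. By (14), the maximum exists and $s\le Ar^3$. Maximality gives $\chi_{4s}\le64\chi_s$. Define
$$H(y)=\sum_{z\in B_{2s}}G(z,y),\qquad\bar I(b)=\sum_{x,z\in B_{2s}}I(x-z,b).$$
By Lemma 4.2, $H\le128\chi_s$ everywhere. By transitivity, $H\ge\chi_s$ on $B_R$.

As in Aizenman's argument [A], we first bound $\bar I$ from below for two distant points, using Lemma 2.4.

**Lemma 4.5.** *If $|v|=R$, then $\bar I(v-o)\ge\chi_s^2/2$.*

*Proof.* By Lemma 2.4,
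$$\bar I(v-o)\ge H(o)H(v)-C\sum_yH(y)^2G(o,y)G(v,y).$$
We show that the last sum is at most an arbitrarily small multiple of $\chi_s^2$. In case (i), this holds for $R$ large, because $G_{\beta_1}(o,\cdot)\in\ell^2$. In case (ii), we split the sum into three parts.

- The vertices within distance $a$ of $o$ or $v$ contribute at most $C\chi_s^2\,\chi_a\,a^{-4}\log a=o(\chi_s^2)$, by (14) and (16).
- The other vertices with $|y|\le a^L/2$ contribute at most $C\eta\chi_s^2$, by Cauchy–Schwarz.
- If $|y|>a^L/2=r^{30}/2$, then (16) gives $H(y)\le Cr^{12}|y|^{-1}\log|y|\le|y|^{-1/2}$. Since $D_b\le C\log b$, the shell $|y|\asymp2^j$ contributes at most $Cj2^{-j}$. The total is $o(1)$. ∎

We now transfer this bound to a single edge. It is essential in case (ii) that the cost is only polynomial in $V(R)$.

**Lemma 4.6.** *Some edge $yy'$ satisfies $\bar I(y-y')\ge cV(R)^{-6}\chi_s^2$.*

*Proof.* Let $\gamma=c_1/V(R)$, and let $S$ be the connected component of $o$ in $\{y\in B_R:G(o,y)\ge\gamma\}$. If $S\subset B_{R-1}$, then (5) gives $\varphi_t(S)\le C\gamma V(R)$. For small $c_1$, this contradicts (6). So there is a path from $o$ to a vertex $v$ with $|v|=R$, of length at most $V(R)$, along which $G(o,\cdot)\ge\gamma$.

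Let $yy'$ be an edge of this path. Put $q=x-z$, $b=y-y'$ and $b'=y+y'-2o$. Expanding by Lemma 2.1 gives
$$\big([q+b]-[q-b]\big)\cdot\big([q+b']-[q-b']\big)=2I(q,y-o)G(o,y')-2I(q,y'-o)G(o,y).$$
By (2) and Cauchy–Schwarz,
$$\big|I(q,y-o)G(o,y')-I(q,y'-o)G(o,y)\big|\le\sqrt{I(q,b)\,I(q,b')}.$$
Two applications of Lemma 2.2(a) give
$$I(q,b')\le G(x,o)\big(G(z,y)+G(z,y')\big)+G(z,o)\big(G(x,y)+G(x,y')\big).$$
Hence $\bar I(b')\le C\chi_s^2$. Summing over $x$ and $z$, and using Cauchy–Schwarz again, we obtain
$$\left|\frac{\bar I(y-o)}{G(o,y)}-\frac{\bar I(y'-o)}{G(o,y')}\right|\le C\gamma^{-2}\chi_s\sqrt{\bar I(y-y')}.$$
The ratio $\bar I(y-o)/G(o,y)$ vanishes at $y=o$. By Lemma 4.5, it is at least $\chi_s^2/2$ at $y=v$. So one of its increments along the path is at least $\chi_s^2/(2V(R))$ in absolute value. ∎

*End of the proof of Lemma 2.7.* Let $yy'$ be the edge given by Lemma 4.6. By mass transport, and since $I\geq0$,
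$$\frac d{dt}\chi_{4s}\ge\frac12\sum_u\sum_{v\sim u}\sum_{z\in B_{4s}}I(o-z,u-v)=\frac12\sum_{v\sim y}\ \sum_{x,z:\ \operatorname{dist}(x,z)\le4s}I(x-z,y-v).$$
The right-hand side is at least $\frac12\bar I(y-y')$.

Consider $Y(t)=\sum_{j\ge0}8^{-j}\chi_{2^jr}(t)$. By (14), the terms with $2^j>Ar^2$ sum to at most $2$. So $Y$ is finite, and $Y\le CM\log r$. For almost every $t\in[\beta_0,\beta_1]$, we conclude that
$$Y'\ge c\,8^{-i}V(R)^{-6}\chi_s^2\ge cV(R)^{-6}M^2\ge\frac{c\,Y^2}{V(R)^6\log^2r}.$$
By (7), $Y(\beta_0)\ge cr$. Integrating the derivative of $-1/Y$ gives
$$\beta_1-\beta_0\le\frac{CV(R)^6\log^2r}{r}\le Cr^{-1/5}\log^2r.$$
This is false for large $r$. So (14) cannot hold. ∎
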